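\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\mathbf e}
\newcommand{\lv}{\mathbf l}
\newcommand{\new}{{\rm new}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Kum}{\operatorname{Kum}}
\newcommand{\Li}{\operatorname{Li}}

\begin{document}
\title{On the rational points of Fermat curves of prime degree over cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
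\maketitle

\begin{abstract}
Let $p\geq 5$ be a prime number, and consider an abelian extension of $\Q$, possibly infinite, which is unramified at $p$ and at all but finitely many primes. We prove that the Fermat curve of degree $p$ has only finitely many points over it, provided that $p$ lies outside a fixed finite set of primes, each of which divides the Bernoulli number $B_{p-3}$. In particular, the conjecture of Parshin and Zarhin holds for these curves over the cyclotomic $\Z_\ell$-extension of $\Q$ for every $\ell\neq p$. The proof does not require the Mordell--Weil group of the Jacobian to be finitely generated.
\end{abstract}

\section{Introduction}

Let $\ell$ be a prime number, $F$ a number field, and $F^{\rm cyc}$ its cyclotomic $\Z_\ell$-extension. Let $\mathcal X$ be a smooth projective curve over $F$ of genus at least $2$.

Mazur \cite{Maz} conjectured that the Mordell--Weil theorem remains true over $F^{\rm cyc}$. Parshin and Zarhin \cite{ZP} made the corresponding conjecture for curves, namely that $\mathcal X(F^{\rm cyc})$ is finite. Siksek and Visser \cite{SV} showed that the finiteness theorems of Siegel and Shafarevich can fail over such fields, so the proof of Faltings \cite{Fal} does not carry over. On the other hand, Mazur's conjecture and Faltings' theorem together imply the conjecture of Parshin and Zarhin (see also \cite{Ray}). In this way one obtains the following result from the work of Kato and Rohrlich.

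\begin{thm}[cf. \cite{Kato} Theorem 14.4, \cite{Roh}, \cite{SV} \S1]\label{known}
Suppose that $F=\Q$ and that $\mathcal X$ has a nonconstant map over $\Q$ to a quotient of a modular Jacobian $J_1(M)$. Then $\mathcal X(\Q(\mu_{N^\infty}))$ is finite for every $N$.
\end{thm}

Let $C_n$ be the Fermat curve of degree $n\geq4$. Theorem \ref{known} applies if $n$ is divisible by $3$, $4$ or $7$, because $C_n$ then covers an elliptic curve. For a prime $p\geq5$ other than $7$, the Jacobian of $C_p$ has no elliptic factor \cite{KR}, and the results that we know of concern finitely many layers at a time. Kolyvagin \cite{Kol} treated the equation of exponent $p$ over the first few layers of $\Q(\mu_{p^\infty})$. Freitas, Kraus and Siksek \cite{FKS} proved the asymptotic Fermat theorem over each layer of $\Q^{\rm cyc}$ for non-Wieferich $\ell\geq5$, with a bound on the exponent that depends on the layer.

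\bigskip

Here we fix the exponent and treat the whole tower. Put
\[
\pounds_m(t)=\sum_{i=1}^{p-1}\frac{t^i}{i^m}\in\F_p[t].
\]
Let $\mathcal E$ be the set of primes $p\geq7$ with both of the following properties: $p$ divides the numerator of $B_{p-3}$, and $\pounds_1$ and $\pounds_3$ have at least $(p-3)/30$ common roots in $\Fb\setminus\{0,1\}$.

\begin{mainthm}[Proposition \ref{stepanov}, Theorems \ref{seven} and \ref{five}]\label{main}
The set $\mathcal E$ is finite. Let $p\geq5$ be a prime number, $N\geq2$ an integer and $F$ a number field. Suppose that
\begin{itemize}
\item[\rm(i)] $F$ is totally real or CM,
\item[\rm(ii)] $p$ does not divide $N$ and is unramified in $F$,
\item[\rm(iii)] the $p$-rank of the class group of $F(\mu_{4pN^n})$ is bounded as $n\to\infty$,
\item[\rm(iv)] $p\notin\mathcal E$.
\end{itemize}
Then $C_p(F(\mu_{N^\infty}))$ is finite.
\end{mainthm}

For abelian $F$, the condition (iii) is a theorem of Washington \cite{Was} and Friedman \cite{Fri}. Taking $F=\Q$, we get an unconditional statement.

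\begin{cor}\label{cor}
Let $p\geq5$ be a prime not in $\mathcal E$. Then $x^p+y^p=1$ has only finitely many solutions in any abelian extension of $\Q$ that is unramified at $p$ and at all but finitely many primes. This applies in particular to the cyclotomic $\Z_\ell$-extension of $\Q$ for every $\ell\neq p$.
\end{cor}

\begin{rem}
(1) The only primes $p<10^9$ dividing $B_{p-3}$ are $16843$ and $2124679$ \cite{MR}. We have not proved that $\mathcal E$ is empty, and we have not tested these two primes. No regularity assumption on $p$ is needed.

(2) Corollary \ref{cor} passes from $C_p$ to $C_n$ for every multiple $n$ of $p$. Combined with Theorem \ref{known}, it shows that $C_n(\Q(\mu_{6^\infty}))$ is finite for every $n\geq4$, unless $n$ or $n/2$ is a product of primes in $\mathcal E$.

(3) The condition (iii) also holds when $F$ is a Galois $p$-extension of an abelian field (Lemma \ref{iii}). For general $F$ it is a hypothesis. We do not treat towers ramified at $p$.
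\end{rem}

We use Chabauty's method with a Selmer group in place of the Mordell--Weil group. This idea was applied to Fermat curves over $\Q$ by McCallum \cite{Mc94}, and was developed further by Poonen and Stoll \cite{PS}, \cite{Sto}. Suppose that a point $P$ is not defined over a certain fixed layer, and let $\gamma P\neq P$ be a conjugate. We divide $\gamma P-P$ by a power of $p$ until its logarithm is primitive. Modulo $p$, this logarithm is then a tangent vector of the curve at each prime above $p$. The condition (iii) imposes linear relations on it. We compute them from the following congruence for a Hodge--Tate period.

\begin{prop}[Proposition \ref{period}]
On $x^p+y^p=1$, let $\e\in H^1_{\text{\rm\'et}}(C_{p,\overline\Q},\Z_p(1))$ lift the class of the covering given by the $p$-th root of $(1-x)/(1-y)$. The holomorphic differential attached to $\e$ is congruent, modulo $\zeta_p-1$, to
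\[
\sum_{i,j\geq1,\ i+j<p}\binom{i+j}{i}x^{i-1}y^{j-p}\,dx.
\]
\end{prop}

There is an obstruction at this point. For points fixed by complex conjugation, the first relation says only that $\pounds_1(x)/(xy)\equiv0$. This excludes the second case of Fermat's equation, but it holds automatically in the first case. The next relation involves a non-split extension of Galois modules, and we have no control of its cohomology along the tower. We get around this with a lattice adapted to the residue discs which actually occur. This shows that they give common roots of $\pounds_1$ and $\pounds_3$, and an identity of Mirimanoff then forces $p\mid B_{p-3}$. A second family of lattices shows that there must be at least $(p-3)/30$ such roots, which Stepanov's method rules out for large $p$.

\bigskip

Section 2 fixes the global setting and draws the consequences of (iii). Section 3 concerns the Jacobian. We describe its Tate module in Subsection 3.1, recall Tate's construction of periods in Subsection 3.2, compute them in Subsection 3.3, and prove a divisibility property of global points in Subsection 3.4. Section 4 contains what we need about the polynomials $\pounds_m$. The main theorem is proved in Section 5.

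\section{The tower and its Galois cohomology}

From now on $p\geq5$, $N$ and $F$ satisfy (i)--(iii). We put $F_n=F(\mu_{4N^n})$ and $F_\infty=\bigcup_nF_n$. These are CM fields unramified at $p$. Their complex conjugation $c$ commutes with $\Gal(F_\infty/F)$. This group has an open subgroup isomorphic to $\prod_{\ell\mid N}\Z_\ell$, and the decomposition group of every finite prime is open in it.

\begin{lemma}\label{iii}
If $F$ is a Galois $p$-extension of an abelian field and $p\nmid N$, then {\rm(iii)} is automatic.
\end{lemma}

\begin{proof}
Friedman \cite{Fri} proved that the $p$-part of the class number is bounded in the compositum of the cyclotomic $\Z_\ell$-extensions of an abelian field, where $\ell$ runs through finitely many primes different from $p$. For the rest we argue as in \cite{Iw73}. In a cyclic extension of degree $p$ with $t$ ramified primes, genus theory and Nakayama's lemma bound the $p$-rank of the upper class group by $p(r+t)$, where $r$ is that of the lower one. In our towers $t$ is bounded.
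\end{proof}

We fix $\overline\Q\subset\Cp$. We call a cofinitely generated discrete $\Z_p[G_\Q]$-module $M$ \emph{admissible} if it is unramified outside $p$ and all its simple subquotients have the form $\F_p(i)$. The letter $\iota$ always denotes an embedding $F_\infty\to\Cp$, and $K_{\iota,n}=\Q_p\cdot\iota(F_n)$. For $q=0,1$ we put
\[
H^q(M)=\varinjlim_nH^q(\operatorname{Spec}\OO_{F_n}[1/p],M),\qquad
H^q_\iota(M)=\varinjlim_nH^q(K_{\iota,n},M).
\]

\begin{lemma}\label{finite}
For every $i$, the following groups are finite:
\[
H^1(\F_p(i))^{c=(-1)^i},\qquad
\ker\Big(H^1(\F_p(i))\longrightarrow\prod_\iota H^1_\iota(\F_p(i))\Big).
\]
\end{lemma}

\begin{proof}
It suffices to bound these groups at each finite level, independently of $n$. Let $A_n$ be the ring of $p$-integers of $F_n(\mu_p)$. Restriction embeds the cohomology at level $n$ in $H^1(A_n,\mu_p)\otimes\mu_p^{\otimes(i-1)}$. The first group goes into the minus part of $H^1(A_n,\mu_p)$, which is an extension of $\operatorname{Pic}(A_n)[p]^-$ by $(A_n^\times/p)^-$. The former is bounded by (iii). The latter is bounded because the field is CM and has a bounded number of primes above $p$. The second group goes into the group of everywhere unramified classes, which is bounded by (iii).
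\end{proof}

We fix an open subgroup $\Gamma$ of $\Gal(F_\infty/F)$ so small that
\begin{itemize}
\item[($\Gamma$1)] its order is prime to $p$,
\item[($\Gamma$2)] it lies in the decomposition group of every prime above $p$,
\item[($\Gamma$3)] it acts trivially on the groups in Lemma \ref{finite},
\item[($\Gamma$4)] at every prime above $p$, it fixes the roots of $\pounds_1$ in the residue field.
\end{itemize}
For a discrete $\Z_{(p)}[\Gamma]$-module $A$ we put $A^\new=\sum_{\gamma\in\Gamma}(\gamma-1)A$, and we call its elements \emph{new}. By ($\Gamma$1), this is the kernel of the averaging projector onto $A^\Gamma$, so $A\mapsto A^\new$ is exact. By ($\Gamma$2), $\Gamma$ acts on each $H^q_\iota(M)$.

\begin{lemma}\label{inj}
Let $M$ be admissible.

{\rm(1)} We have $H^0(M)^\new=0$ and $H^0_\iota(M)^\new=0$.

{\rm(2)} The map $H^1(M)^\new\to\prod_\iota H^1_\iota(M)$ is injective.
\end{lemma}

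\begin{proof}
For $M=\F_p(i)$ the groups $H^0$ are zero unless $M$ is the trivial module, and (2) follows from ($\Gamma$3). Induction on the length gives (1) for finite $M$, hence for all $M$. Therefore $H^1(-)^\new$ and $H^1_\iota(-)^\new$ are left exact on admissible modules, and (2) follows for finite $M$ by induction. In general, a new class comes from a new class of some $M[p^m]$. If the former is locally trivial, so is the latter, by left exactness.
\end{proof}

\section{The formal group and the Hodge--Tate periods}

Let $C$ be the curve $X^p+Y^p+Z^p=0$ over $\Q$, and $J$ its Jacobian. We write $(X:Y:Z)=(x:y:-1)$, so that $x^p+y^p=1$. Fix a primitive $p$-th root of unity $\zeta$ and put $\lambda=\zeta-1$. The valuation $v$ of $\Cp$ is normalized by
\[
v(\lambda)=1,\qquad v(p)=p-1.
\]
Let $\OO$ be the ring of integers of $\Cp$, $\m$ its maximal ideal, $U=1+\m$, and $W$ the ring of integers of $\Q_p^{\rm ur}$. We write $[b]\in\Z_p$ for the Teichm\"uller lift of $b\in\F_p$, and $\kappa$ for the mod $p$ cyclotomic character.

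Let $\mathcal I$ be the set of triples of positive integers with sum $p$. The forms
\[
\omega_{ijk}=X^{i-1}Y^{j-1}Z^{k-1}\,\frac{Z\,dX-X\,dZ}{Y^{p-1}}=(-1)^kx^{i-1}y^{j-1}\frac{dx}{y^{p-1}}\qquad((i,j,k)\in\mathcal I)
\]
are a basis of the holomorphic differentials. A permutation of $X,Y,Z$ permutes them and multiplies them by its sign. We put $\Omega=\bigoplus\OO\,\omega_{ijk}$.

\subsection{The Tate module}

Put $T=\Hom(T_pJ,\Z_p(1))=H^1_{\text{\'et}}(C_{\overline\Q},\Z_p(1))$ and $V=T\otimes\Q_p$. Here we identify $\Hom(J[p^n],\mu_{p^n})$ with $H^1(C_{\overline\Q},\mu_{p^n})$ by pulling back the covering $p^n:J\to J$ along the Abel--Jacobi map.

Let $g_1$ and $g_2$ be the automorphisms multiplying $X$ and $Y$ by $\zeta$, respectively. They act on $V$ and on differentials by pull-back. Put $R=\Z_p[g_1]/(1+g_1+\dots+g_1^{p-1})$. As is well known, $V=\bigoplus_{a=1}^{p-2}V_a$, where $V_a$ is one-dimensional over $R[1/p]$ and $g_2=g_1^a$ on $V_a$. We put
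\[
\pi_1=\sum_{b\in\F_p^\times}[b]^{-1}g_1^b,\qquad
\pi_2=\sum_{b\in\F_p^\times}[b]^{-1}g_2^b,\qquad
\varpi=\sum_{b\in\F_p^\times}[b]^{-1}\zeta^b.
\]
Then $v(\varpi)=1$, and $\pi=\pi_1$ is a uniformizer of $R$. For $\sigma\in G_\Q$ we have
\begin{equation}\label{pi}
\pi_1\omega_{ijk}=[i]\varpi\,\omega_{ijk},\qquad
\pi_2\omega_{ijk}=[j]\varpi\,\omega_{ijk},\qquad
\sigma\pi_m\sigma^{-1}=[\kappa(\sigma)]\pi_m.
\end{equation}

The next lemma is known (cf. \cite{Iw75}, \cite{Gre}, \cite{Iha}). We include the short proof.

\begin{lemma}\label{jacobi}
An element $\sigma\in G_{\Q(\zeta)}$ acts on $V_a$ by some $\psi_a(\sigma)\in1+\pi^3R$. If $p\geq7$, there is $\chi(\sigma)\in\Z_p$ such that, for all $a$,
\[
\psi_a(\sigma)\equiv1+\chi(\sigma)\,a(a+1)\,\pi^3\pmod{\pi^5}.
\]
\end{lemma}

\begin{proof}
By Chebotarev's theorem we may take for $\sigma$ the geometric Frobenius at a prime of degree one and norm $q\equiv1\pmod p$. By Weil \cite{Wei}, it acts on $V_a$ by $q^{-1}\mathbf j(1,a)$, where
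\[
\mathbf j(b,b')=-\sum_{t\in\F_q\setminus\{0,1\}}g_1^{\,b\nu(t)+b'\nu(1-t)}\in R
\]
for a suitable surjection $\nu:\F_q^\times\to\Z/p$. In $R/p=\F_p[\pi]/(\pi^{p-1})$ we have $g_1^b=\sum_{n\leq p-2}(-b\pi)^n/n!$. Hence $\mathbf j(b,b')\equiv\sum_{n\leq p-2}P_n(b,b')\pi^n$, where $P_n$ is a binary form of degree $n$ over $\F_p$. Since $\mathbf j=1$ at $(1,0)$, $(0,1)$ and $(1,-1)$, we see that $P_0=1$ and that $bb'(b+b')$ divides $P_n$ for $n\geq1$. So $P_1=P_2=0$, and $P_3$ is a multiple of $bb'(b+b')$. If $p\geq7$, the relation $\mathbf j(1,a)\mathbf j(-1,-a)=q$ gives $2P_4(1,a)=0$.
\end{proof}

Thus $G_{\Q(\zeta)}$ acts on $V$ through a pro-$p$ group. We can therefore choose $\tau\in G_\Q$ such that $\kappa(\tau)$ generates $\F_p^\times$ and $\tau^{p-1}=1$ on $V$.

The divisor of $(1-x)/(1-y)$ is divisible by $p$, so this function defines a $G_\Q$-invariant class in $T/pT$. By averaging, we lift it to an element $\e\in T$ fixed by $\tau$. Let $\e_a$ be the component of $\e$ in $V_a$, and put $\Lambda=\bigoplus_aR\,\e_a$. Each $\pi^r\Lambda$ is $G_\Q$-stable.

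\subsection{The formal group}

The abelian variety $J$ has complex multiplication, so it extends to an abelian scheme over $\OO$. Let $\widehat J\subset J(\Cp)$ be the kernel of reduction. It is a divisible group. By Cartier duality, each $e\in T$ defines an analytic homomorphism $\alpha_e:\widehat J\to U$ (\cite{Tat} \S4). The value $\alpha_e(Q)$ is $\Z_p$-bilinear in $e$ and $Q$, agrees with the tautological pairing when $Q$ is torsion, and satisfies
\[
\sigma(\alpha_e(Q))=\alpha_{\sigma e}(\sigma Q)\qquad(\sigma\in G_{\Q_p}).
\]
We regard the invariant differential $\omega_e=d\log\alpha_e$ as a holomorphic differential on $C_{\Cp}$, and extend $e\mapsto\omega_e$ linearly to $V$. This map commutes with $G_{\Q_p}$, $g_1$ and $g_2$. We write $\int_Q\omega$ for the $p$-adic abelian integral, so that $\log\alpha_e(Q)=\int_Q\omega_e$.

Let $P_1=(x_1,y_1)$ be a point of $C$ with $x_1\in\OO$ and $y_1\in\OO^\times$. If $x=x_1+\lambda s$, then $x^p-x_1^p\in\lambda^ps\,\OO[s]$, and the binomial series gives
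\[
y=y_1\big(1-(x^p-x_1^p)/y_1^p\big)^{1/p}\in y_1+\lambda s\,\OO[[s]].
\]
Hence the points congruent to $P_1$ modulo $\lambda\m$ form an open disc $D(P_1)$ with coordinate $s\in\m$. On it we have $\omega_{ijk}\in\OO[[s]]\,dx$.

The following approximation goes back to Coleman \cite{Col} and McCallum \cite{Mc88}.

\begin{lemma}\label{disc}
Let $e\in T$. On $D(P_1)$ we have $\omega_e\in\OO[[s]]\,ds$. If the class of $e$ in $T/pT$ is defined by a function $u$ without zeros or poles on $D(P_1)$, then
\[
\omega_e\equiv du/u\pmod{p\,\OO[[s]]\,ds}.
\]
\end{lemma}

\begin{proof}
The map $P\mapsto P-P_1$ sends the disc into $\widehat J$. Indeed, on any closed subdisc it extends to a formal model whose special fibre is a connected union of rational curves, and an abelian variety contains no rational curve. So $\alpha_e$ restricts to a unit of $\OO[[s]]$, which gives the first assertion.

Since $\alpha_e(pQ)=\alpha_e(Q)^p$, the $\mu_p$-torsor attached to $e$ is, over $\widehat J$, the torsor of $p$-th roots of $\alpha_e$. Hence $u=\alpha_eh^p$ on the disc for an invertible analytic function $h$. Such an $h$ is a constant times a unit of $\OO[[s]]$.
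\end{proof}

\subsection{The periods of the Fermat curve}

\begin{prop}\label{period}
We have
\[
\omega_{\e}\equiv\sum_{(i,j,k)\in\mathcal I}\frac{k}{i!\,j!\,k!}\,\omega_{ijk}\pmod{\lambda\Omega}.
\]
\end{prop}

\begin{proof}
Write $\omega_\e=G(x,y)\,dx/y^{p-1}$ with $\deg G\leq p-3$. On $D((0,1))$ we have $x=\lambda s$ and $y=1+\lambda\eta$ with $\eta\in s^p\OO[[s^p]]$. The class of $\e$ is also defined by
\[
u=x^p\,\frac{1-x}{1-y}=(1-x)\prod_{b=1}^{p-1}(y-\zeta^b).
\]
The last product is $\lambda^{p-1}$ times a unit of $\OO[[s^p]]$. So Lemma \ref{disc} gives $\omega_\e\equiv-dx/(1-x)$ modulo $p\,\OO[[s]]\,ds$. Since $dx=\lambda\,ds$ and $y^p\equiv1\pmod{\lambda^p}$, we obtain
\[
G\equiv\frac{-1}{(1-x)y}\equiv G_0:=-\sum_{m+n\leq p-3}x^m(1-y)^n\pmod{\lambda^{p-2}\OO[[s]]}.
\]
The reduction of $\eta$ satisfies the irreducible equation $\bar\eta^p-\bar\eta+s^p=0$. Hence the monomials $s^m\bar\eta^n$ with $m+n\leq p-3$ are linearly independent over $\Fb$. It follows that the coefficient of $x^m(1-y)^n$ in $G-G_0$ is divisible by $\lambda^{p-2-m-n}$, and so by $\lambda$. Finally, the coefficient of $x^{i-1}y^{j-1}$ in $G_0$ is
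\[
(-1)^j\binom{p-1-i}{j}\equiv\binom{i+j}{i}\equiv\frac{(-1)^kk}{i!\,j!\,k!}\pmod p.\qedhere
\]
\end{proof}

In particular $\omega_e\in\lambda^r\Omega$ for $e\in\pi^r\Lambda$.

By a \emph{function of degree $m$} we mean a map $H$ from $\{(i,j,k)\in(\F_p^\times)^3\mid i+j+k=0\}$ to $\F_p$ such that $H(bi,bj,bk)=b^mH(i,j,k)$ for $b\in\F_p^\times$. For an integer $r$ and a function $H$ of degree $r+1$, we put
\[
e(H,r)=\pi^r\sum_a\Big[\frac{H(1,a,-1-a)}{-1-a}\Big]\e_a\in\pi^r\Lambda.
\]
The element $\tau$ acts on $e(H,r)$ by $[\kappa(\tau)]^r$. By (\ref{pi}) and Proposition \ref{period},
\begin{equation}\label{eH}
\omega_{e(H,r)}\equiv\varpi^r\sum_{\mathcal I}\frac{H(i,j,k)}{i!\,j!\,k!}\,\omega_{ijk}\pmod{\lambda^{r+1}\Omega}.
\end{equation}

The next estimate is needed only for primes dividing $B_{p-3}$.

\begin{prop}\label{small}
Let $t\in\Fb\setminus\{0,1\}$ and $d\in\Fb$. Let $\varphi$ be a $\Cp$-linear form on $\Omega[1/p]$ such that each $\varphi(\omega_{ijk})$ lies in $W$ and reduces to $d\,t^{i-1}(1-t)^{j-1}(-1)^{k-1}$. Let $A\in\Z_p[u_1,u_2]$ be a form of degree $n\geq10$ whose reduction is divisible by $((1-t)u_1-tu_2)^{10}$. Then
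\[
v\big(\varphi(A(\pi_1,\pi_2)\,\omega_e)\big)\geq3\qquad\text{for all }e\in T.
\]
\end{prop}

\begin{proof}
Put $w=x+y-1$, and write $\omega_e=G\,dx/y^{p-1}$ with $G=\sum_{a+b\leq p-3}c_{ab}w^ax^b$. We first show that
\begin{equation}\label{gauss}
v(c_{ab})\geq-2-a.
\end{equation}
Take $x_1\in\OO$ with $1-x_1\in\OO^\times$, and $y_1$ with $y_1^p=1-x_1^p$. Lemma \ref{disc} gives $v(G(x_1,\zeta^hy_1))\geq-1$ for all $h$. The $p$ numbers $(\zeta^hy_1-y_1)/\lambda$ are distinct modulo $\m$. By interpolation, $G(x_1,y)=\sum_mq_m(y-y_1)^m$ with $v(q_m)\geq-1-m$. Now $y-y_1=w-w_1$, where $w_1=x_1+y_1-1$. As $w_1^p\in p\OO$, we have $v(w_1)\geq1-1/p$. Hence
\[
v\Big(\sum_bc_{ab}x_1^b\Big)\geq\min_{a\leq m\leq p-3}\big(-1-m+(m-a)(1-1/p)\big)\geq-2-a.
\]
Since $x_1$ runs through infinitely many residue classes, (\ref{gauss}) follows.

Put $\varphi_{ab}=\varpi^{-n}\varphi\big(A(\pi_1,\pi_2)(w^ax^b\,dx/y^{p-1})\big)$. By (\ref{pi}), it lies in $W$ and reduces to the value at $(x,y)=(t,1-t)$ of
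\[
-d\,(xy)^{-1}A(x\partial_x,y\partial_y)(xy\,w^ax^b).
\]
Filter $\Fb[x,y]$ by giving $x-t$ order $1$ and $w$ order $2$. Every derivation lowers the order by at most $2$. The derivation $(1-t)x\partial_x-ty\partial_y$ lowers it by at most $1$, since it sends $w$ to a polynomial vanishing at $(t,1-t)$. Factoring $A$ into linear forms over $\Fb$, we see that $A(x\partial_x,y\partial_y)$ lowers the order by at most $2n-10$. So $\varphi_{ab}\in pW$ when $a>n-5$.

By (\ref{gauss}), the valuation of $\varpi^nc_{ab}\varphi_{ab}$ is therefore at least $n-2-a\geq3$ if $a\leq n-5$, and at least $n-2-a+p-1\geq n$ otherwise.
\end{proof}

\subsection{The periods of new points}

For $\xi\in J(F_\infty)\otimes\Q$ we define
\[
\phi_\iota=\phi_{\iota,\xi}:V\longrightarrow\Cp,\qquad\phi_\iota(e)=\int_{\iota\xi}\omega_e.
\]
This map commutes with the Galois group of $K_{\iota,n}$ for large $n$.

Let $L\subset V$ be a finitely generated $G_\Q$-stable $\Z_p$-submodule. The module $L^*=\Hom(L,\mu_{p^\infty})$ is admissible, by Lemma \ref{jacobi} and because $J$ has good reduction outside $p$. The Kummer map, followed by $V_pJ\to L^*$, gives a class $\Kum_L(\xi)\in H^1(L^*)$. The map $\Kum_L$ commutes with $\Gamma$ and $c$.

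\begin{lemma}\label{kummer}
The image of $\Kum_L(\xi)$ in $H^1_\iota(L^*)$ is the image of $\phi_\iota|_L$ under the connecting map of
\[
0\longrightarrow L^*\longrightarrow\Hom_{\Z_p}(L,U)\overset{\log}{\longrightarrow}\Hom_{\Z_p}(L,\Cp)\longrightarrow0.
\]
\end{lemma}

\begin{proof}
Choose $m$ with $p^mL\subset T$. Every point of $J(K_{\iota,n})$ has a nonzero multiple in the divisible group $\widehat J$, so there is $Q\in\widehat J$ with $Q\otimes1=p^{-m}\iota\xi$. Then $\Phi(e)=\alpha_{p^me}(Q)$ satisfies $\log\Phi=\phi_\iota$. Its coboundary $(\sigma\Phi/\Phi)(e)=\alpha_{p^me}(\sigma Q-Q)$ is the Kummer cocycle.
\end{proof}

We shall use the theorem of Ax \cite{Ax}, which reads as follows in our normalization. Let $K/\Q_p$ be finite, and suppose that $u\in\Cp$ satisfies $v(\sigma u-u)\geq b$ for all $\sigma\in G_K$. Then there is $u_0\in K$ with $v(u-u_0)\geq b-\frac p{p-1}$.

\begin{prop}\label{key}
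Let $L_0\subset L$ be finitely generated $G_\Q$-stable submodules of $V$ such that $L/L_0$ is zero or isomorphic to $\F_p(r)$. Let $\xi\in J(F_\infty)\otimes\Q$ be new, with $c\xi=(-1)^{r+1}\xi$. Suppose that $b>\frac p{p-1}$ and that $v(\phi_\iota(e))\geq b$ for all $\iota$ and all $e\in L_0$. Then, for all $\iota$ and all $e\in L$,
\[
v(\phi_\iota(e))\geq p\,\min\Big\{1,\ b-\frac p{p-1}\Big\}-(p-1).
\]
The right-hand side is $1$ for $b=3$, is greater than $-1$ for $b=2$, and is greater than $-3$ for $b=2-\frac1{p-1}$.
\end{prop}

\begin{proof}
Since $b>1$, the map $\exp\circ\,\phi_\iota:L_0\to U$ is defined, and it is an equivariant lift of $\phi_\iota$. So $\Kum_{L_0}(\xi)$ is locally trivial by Lemma \ref{kummer}, and it is zero by Lemma \ref{inj} (2). Hence $\Kum_L(\xi)$ comes from $H^1((L/L_0)^*)$. We may take the preimage to be new and to have eigenvalue $(-1)^{1-r}$ under $c$. As $(L/L_0)^*$ is zero or $\F_p(1-r)$, this preimage vanishes by ($\Gamma$3). Thus $\Kum_L(\xi)=0$.

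Fix $\iota$. Since $U$ is divisible, $\exp\circ\,\phi_\iota$ extends to a homomorphism $\Phi:L\to U$, and then $\log\Phi=\phi_\iota$. The cocycle $\sigma\mapsto\sigma\Phi/\Phi$ defines a class $\beta(\xi)\in H^1_\iota((L/L_0)^*)$, independent of the extension. The map $\beta$ is additive and $\Gamma$-equivariant on the module of all elements of $J(F_\infty)\otimes\Q$ satisfying our bound on $L_0$. So $\beta(\xi)$ is new. Its image in $H^1_\iota(L^*)$ is zero by Lemma \ref{kummer}, and $H^0_\iota(L_0^*)^\new=0$. Therefore $\beta(\xi)=0$, and we may choose $\Phi$ equivariant over $K_{\iota,n}$ for some $n$.

Put $K=K_{\iota,n}(\zeta)$, so that $v(K^\times)=\Z$. Let $e\in L$ and $u=\Phi(e)$. For $\sigma\in G_K$ we have $\sigma e-e\in L_0$, so $\sigma u/u=\exp\phi_\iota(\sigma e-e)$ and $v(\sigma u-u)\geq b$. Let $u_0\in K$ be given by Ax's theorem. Then $u_0\in U$, so $v(u_0-1)\geq1$. Hence $v(u-1)\geq b':=\min\{1,b-\frac p{p-1}\}$, and so $v(u^p-1)\geq pb'$. Since $u^p=\exp(p\,\phi_\iota(e))$, the assertion follows.
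\end{proof}

\section{Finite polylogarithms}

In this section we work in characteristic $p$ on the line $x+y+z=0$, and identify $t$ with the point $(t:1-t:-1)$. For a function $H$ of any degree and for odd $m$, we put
\[
M_H=\sum_{\mathcal I}H(i,j,k)\,\frac{x^{i-1}y^{j-1}z^{k-1}}{i!\,j!\,k!},\qquad
\Theta_m(x,y)=\sum_{i=1}^{p-1}\frac{(-x)^iy^{p-i}}{i^m}.
\]
We have $\Theta_m(x,y)=\Theta_m(y,x)$. At $(x,y,z)=(t,1-t,-1)$,
\begin{equation}\label{theta}
\Theta_m(z,x)=-\pounds_m(t),\quad\Theta_m(y,z)=-\pounds_m(1-t),\quad\Theta_m(x,y)=(1-t)^p\pounds_m\Big(\frac t{t-1}\Big).
\end{equation}
The form $\Theta_1(x,y)$ is the reduction of $(x^p+y^p-(x+y)^p)/p$, so it is symmetric in $x,y,z$. Thus $\Pi=\Theta_1/(xyz)$ is a symmetric form of degree $p-3$, and $\Pi(0,1,-1)=1$. Its zeros are the roots of $\pounds_1$ other than $0$ and $1$.

\begin{lemma}\label{M}
{\rm(1)} If $G$ is a ternary form of degree $p-3$ over $\F_p$, then $M_{ijkG}=G(x,y,z)$.

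{\rm(2)} If $H$ is a ternary form over $\F_p$ of even degree $p-m$, with $2\leq p-m\leq p-1$, then
\[
-xyz\,M_H=H(1,-1,0)\Theta_m(x,y)+H(0,1,-1)\Theta_m(y,z)+H(-1,0,1)\Theta_m(z,x).
\]
In particular, $H=i^{p-1}$ gives $M_1=-2\Pi$.
\end{lemma}

\begin{proof}
Write $i^{\underline a}=i(i-1)\cdots(i-a+1)$. For $1\leq n=a_1+a_2+a_3\leq p$, we have in $\Z_{(p)}[x,y,z]$
\[
\sum_{\substack{i,j,k\geq0\\i+j+k=p}}i^{\underline{a_1}}\,j^{\underline{a_2}}\,k^{\underline{a_3}}\,\frac{x^iy^jz^k}{i!\,j!\,k!}=x^{a_1}y^{a_2}z^{a_3}\frac{(x+y+z)^{p-n}}{(p-n)!}.
\]
Expand a form $H$ in such products. On the line, the corresponding sum for $H$ is then $H(x,y,z)$ if $\deg H=p$, and $0$ if $1\leq\deg H<p$. This proves (1).

In (2), the terms with an index equal to $p$ vanish modulo $p$, since $\deg H\geq2$. The other terms with $k=0$ add up to $H(1,-1,0)\Theta_m(x,y)$, because $1/(i!\,(p-i)!)\equiv(-1)^i/i$. The terms with $i=0$ or $j=0$ are similar, and the remaining ones give $xyz\,M_H$.
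\end{proof}

We call a finite subset $S\subset\Fb\setminus\{0,1\}$ \emph{symmetric} if it is stable under $t\mapsto t^p$, $t\mapsto1-t$ and $t\mapsto1/t$. The last two maps generate the permutations of $x,y,z$.

\begin{lemma}\label{boot}
Let $p\geq7$, and let $S$ be a symmetric set of zeros of $\Pi$. Suppose that $M_H$ vanishes on $S$ for every ternary form $H$ of degree $p-3$ over $\F_p$ that vanishes on $S$. Then $\pounds_3$ vanishes on $S$. If moreover $S\neq\emptyset$, then $p\mid B_{p-3}$.
\end{lemma}

\begin{proof}
Put $f=\prod_{t\in S}(x+tz)$, a form over $\F_p$. If $|S|\leq p-5$, take $H=x^{p-4-|S|}zf$. Of the three values of $H$ in Lemma \ref{M} (2), only $H(-1,0,1)$ is nonzero. Hence $\pounds_3$ vanishes on $S$.

We show that $|S|\geq p-4$ is impossible. In that case $\Pi/f$ has degree at most $1$. No point of the line is fixed by all permutations, so $\Pi/f$ is constant, and $\Pi$ has simple zeros. As $\Pi=(x^2+xy+y^2)^2$ for $p=7$, we get $p\geq11$. The hypothesis for $H=\Pi$ shows that $M_\Pi$ is a constant multiple of $\Pi$. By Lemma \ref{M} (2) and (\ref{theta}),
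\[
\pounds_3(t)+\pounds_3(1-t)-(1-t)^p\pounds_3\Big(\frac t{t-1}\Big)
\]
is then a constant multiple of $\pounds_1(t)=t+t^2/2+t^3/3+\cdots$. Modulo $t^4$ we have $\pounds_3(1-t)\equiv t^3/6$, and the displayed polynomial is congruent to $2t+t^2+\frac{107}{108}t^3$. So $\frac{107}{108}-\frac23=\frac{35}{108}$ vanishes in $\F_p$, which contradicts $p\geq11$.

For the last assertion we use the identity
\begin{align*}
\tfrac16\pounds_1(t)^3={}&t^p\pounds_3(t)+(1-t^p)\pounds_3(1-t)+t^{2p}(1-t^p)\pounds_3(1-1/t)\\
&+\tfrac23\,t^p(1-t^p)\pounds_3(-1),
\end{align*}
stated by Mirimanoff and proved in \cite{DS} Theorem 2 and \cite{MT} \S3. At $t\in S$ it gives $\pounds_3(-1)=0$. Finally, $\pounds_3(-1)\equiv-\frac12B_{p-3}$ by \cite{MT} \S4.
\end{proof}

\begin{lemma}\label{many}
Let $t\in\Fb\setminus\{0,1\}$ and $h\geq1$. Suppose that $\sum_{i=1}^{p-1}i^nt^i=0$ for all odd $n$ with $h<n\leq p-2$. Then $3h\geq p-3$.
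\end{lemma}

\begin{proof}
The formula $\mu(i)=t^i-t^{p-i}$ $(0<i<p)$ defines an odd function on $\F_p^\times$. It is nonzero, since $\mu(\frac{p-1}2)\neq0$. Expanding it in the characters $i^{-n}$ and using the hypothesis, we get $\mu(i)=f(i)$ for a nonzero odd polynomial $f$ in $1/X$ of degree at most $h$. The rational function
\[
f(X+1)+f(X-1)-(t+t^{-1})f(X)
\]
has a pole at $X=1$, and its numerator has degree at most $3h$. It vanishes at the $p-3$ points $2,\dots,p-2$.
\end{proof}

The next proof is Stepanov's method, in the form used by Heath-Brown \cite{HB} for $\pounds_1$.

\begin{prop}\label{stepanov}
The number of common roots of $\pounds_1$ and $\pounds_3$ in $\Fb$ is $o(p)$ as $p\to\infty$. In particular $\mathcal E$ is finite.
\end{prop}

\begin{proof}
Define a derivation $\partial$ of $\Z[t,u_0,u_1,u_2,u_3]$ by
\[
\partial t=t(1-t),\quad\partial u_0=0,\quad\partial u_1=t-u_0,\quad\partial u_2=(1-t)u_1,\quad\partial u_3=(1-t)u_2.
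\]
Under $\Psi\mapsto\Psi_p=\Psi(t,t^p,\pounds_1,\pounds_2,\pounds_3)\in\F_p[t]$, it becomes $t(1-t)\,d/dt$.

Fix a large integer $B$ and put $D=\lfloor B^2/24\rfloor$. Consider polynomials $\Psi$ of degree less than $D$ in $t$ and of total degree at most $B$ in the $u_i$. They have $D\binom{B+4}4$ coefficients. The conditions
\[
\partial^m\Psi\,|_{u_1=u_3=0}=0\qquad(0\leq m<D)
\]
amount to fewer than $2D^2\binom{B+2}2\leq D\binom{B+4}4$ linear equations. So there is a nonzero solution over $\Z$. After dividing by a power of $u_0$, we may assume $\Psi|_{u_0=0}\neq0$.

The polylogarithms $\Li_1,\Li_2,\Li_3$ are algebraically independent over $\mathbb C(t)$. Indeed, their monodromy group contains the translations by $2\pi\sqrt{-1}\,(1,l,l^2/2)$, where $l$ runs through the branches of $\log t$, and these generate a Zariski dense subgroup of $\mathbb G_a^3$. Hence $\Psi(t,0,\Li_1,\Li_2,\Li_3)$ is a nonzero element of $\Q[[t]]$. Its terms of degree less than $p$ reduce to those of $\Psi_p$. So $\Psi_p\neq0$ for all large $p$.

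Now $\deg\Psi_p<D+Bp$. If $p>D$, then $\Psi_p$ vanishes to order at least $D$ at each common root other than $0$ and $1$. So there are at most $3+Bp/D$ common roots, and $B/D\to0$ as $B\to\infty$.
\end{proof}

\section{Rational points}

\subsection{Linear relations}

We call $\xi\in J(F_\infty)\otimes\Q$ \emph{integral} if $\int_{\iota\xi}\omega_{ijk}\in W$ for all $\iota$ and all $(i,j,k)\in\mathcal I$. We then write $\lv_\iota(\xi)\in\Fb^{\,\mathcal I}$ for the reduction of this vector of integrals. Note that $c\xi$ is also integral, with $\lv_\iota(c\xi)=\lv_{\iota c}(\xi)$. We put
\[
\langle H,\lv\rangle=\sum_{\mathcal I}\frac{H(i,j,k)}{i!\,j!\,k!}\,\lv_{ijk}.
\]

\begin{prop}\label{rel}
Let $\xi$ be new and integral.

{\rm(1)} If $c\xi=-\xi$, then $\langle H,\lv_\iota(\xi)\rangle=0$ for all $\iota$ and all $H$ of degree $1$.

{\rm(2)} If $c\xi=\xi$, then $\langle H,\lv_\iota(\xi)\rangle=0$ for all $\iota$ and all $H$ of degree $0$.

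{\rm(3)} Let $p\geq7$ and $c\xi=\xi$, and let $H$ have degree $-2$. If $\langle ijkH,\lv_\iota(\xi)\rangle=0$ for all $\iota$, then $\langle H,\lv_\iota(\xi)\rangle=0$ for all $\iota$.
\end{prop}

\begin{proof}
We have $\phi_\iota(\pi^m\Lambda)\subset\lambda^m\OO$ for all $m$. Put $r=0,-1,-3$ in the three cases, and $e=e(H,r)$. By (\ref{eH}), we have to show that $v(\phi_\iota(e))>r$.

For (1) and (2), put $L_0=\pi^{r+3}\Lambda$ and $L=L_0+\Z_pe$. By Lemma \ref{jacobi}, $L$ is stable and $L/L_0$ is zero or $\F_p(r)$. Proposition \ref{key} with $b=r+3$ gives the result.

For (3), put $e'=e(ijkH,0)$, $L_0=\pi^2\Lambda+\Z_pe'$ and $L=L_0+\Z_pe$. By Lemma \ref{jacobi},
\[
\sigma e'\equiv e'\pmod{\pi^3\Lambda}\quad(\sigma\in G_\Q),\qquad
\sigma e\equiv e-\chi(\sigma)e'\pmod{\pi^2\Lambda}\quad(\sigma\in G_{\Q(\zeta)}).
\]
Moreover $pe\in\pi^{p-4}\Lambda\subset L_0$. So $L_0$ and $L$ are stable, and $L/L_0$ is zero or $\F_p(-3)$.

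The hypothesis says that $u=\phi_\iota(e')$ lies in $\m$. Over the unramified field $K_{\iota,n}$, with $n$ large, we have $v(\sigma u-u)\geq3$. By Ax's theorem there is $u_0\in K_{\iota,n}$ with $v(u-u_0)\geq2-\frac1{p-1}$. Then $v(u_0)>0$, so $u_0\in pW$, and therefore $v(u)\geq2-\frac1{p-1}$. Proposition \ref{key} with $b=2-\frac1{p-1}$ gives the result.
\end{proof}

The next lemma supplies the elements $\xi$ to which we apply these relations.

\begin{lemma}\label{tangent}
{\rm(1)} Let $P\in C(F_\infty)$ and $\gamma\in\Gamma$. For every $\iota$, the points $\iota P$ and $\iota\gamma P$ have the same reduction, which is a zero of $xyz\,\Pi$ on the line $x+y+z=0$.

{\rm(2)} Let $P\neq P'$ be points of $C(W)$ with the same reduction $(\bar x:\bar y:\bar z)$. There is a nonzero $\delta\in W$ such that each $\delta^{-1}\int_P^{P'}\omega_{ijk}$ lies in $W$ and reduces to $\bar x^{i-1}\bar y^{j-1}\bar z^{k-1}$.
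\end{lemma}

\begin{proof}
(1) Write $\iota P=(X:Y:Z)$ with coprime coordinates in $W$. Then $X+Y+Z\in pW$, so $Z^p\equiv-(X+Y)^p\pmod{p^2}$. Hence the reduction is a zero of $\Theta_1$, and it is fixed by $\Gamma$ because of ($\Gamma$4).

(2) After permuting the coordinates, we may assume $\bar y\bar z\neq0$. Then $P'\in D(P)$, and $\varepsilon=x(P')-x(P)$ is a nonzero element of $pW$. Write $\omega_{ijk}=\sum_nh_ns^n\,dx$ with $h_n\in\OO$. Then
\[
\varepsilon^{-1}\int_P^{P'}\omega_{ijk}=\sum_{n\geq0}h_n\frac{(\varepsilon/\lambda)^n}{n+1}\equiv h_0\pmod\m,
\]
because $n(p-2)>v(n+1)$ for $n\geq1$. The left-hand side lies in $\Q_p^{\rm ur}$. So we may take for $\delta$ a suitable unit multiple of $\varepsilon$.
\end{proof}

\subsection{The case $p\geq7$}

\begin{thm}\label{seven}
Suppose that $p\geq7$ and $p\notin\mathcal E$. Then $\Gamma$ fixes every point of $C(F_\infty)$, and $C(F_\infty)$ is finite.
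\end{thm}

\begin{proof}
The fixed field of $\Gamma$ is a number field, so the second assertion follows from the first and Faltings' theorem. Suppose that $\gamma P\neq P$ for some $P\in C(F_\infty)$ and $\gamma\in\Gamma$. We show that $p\in\mathcal E$.

By Lemma \ref{tangent}, for a suitable $m$ the new element $\xi=p^{-m}(\gamma P-P)$ is integral, and
\[
\lv_\iota(\xi)=d_\iota\,\big(x_\iota^{i-1}y_\iota^{j-1}z_\iota^{k-1}\big)_{(i,j,k)\in\mathcal I}.
\]
Here $Q_\iota=(x_\iota,y_\iota,z_\iota)$ represents the reduction of $\iota P$, and the $d_\iota\in\Fb$ are not all zero. Thus $\langle H,\lv_\iota(\xi)\rangle=d_\iota M_H(Q_\iota)$.

Put $\xi^\pm=(\xi\pm c\xi)/2$. Proposition \ref{rel} (1) for $\xi^-$ and Lemma \ref{M} (1) give
\[
d_\iota G(Q_\iota)=d_{\iota c}G(Q_{\iota c})
\]
for every monomial $G$ of degree $p-3$. This says that $\lv_\iota(\xi)=\lv_\iota(c\xi)$. Hence $\lv_\iota(\xi^+)=\lv_\iota(\xi)$, and from now on we work with $\xi^+$.

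Proposition \ref{rel} (2) with $H=1$ gives $d_\iota\Pi(Q_\iota)=0$. So each $Q_\iota$ with $d_\iota\neq0$ corresponds to a zero $t_\iota\in\Fb\setminus\{0,1\}$ of $\Pi$. Let $S$ be the smallest symmetric set containing these $t_\iota$. It is a nonempty set of zeros of $\Pi$.

Let $H$ be a ternary form of degree $p-3$ over $\F_p$ vanishing on $S$. It defines a function of degree $-2$. By Lemma \ref{M} (1), we have $\langle ijkH,\lv_\iota(\xi^+)\rangle=d_\iota H(Q_\iota)=0$ for all $\iota$. So $M_H$ vanishes at each $t_\iota$, by Proposition \ref{rel} (3). The same applies to the forms obtained from $H$ by permuting the variables, and $M_H$ has coefficients in $\F_p$. Hence $M_H$ vanishes on $S$. By Lemma \ref{boot}, $S$ consists of common roots of $\pounds_1$ and $\pounds_3$, and $p\mid B_{p-3}$.

It remains to prove that $30|S|\geq p-3$. Let $n$ be odd with $10|S|<n\leq p-2$. Let $A\in\Z_p[u_1,u_2]$ be a form of degree $n$ lifting
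\[
u_1^{\,n-10|S|}\prod_{t\in S}\big((1-t)u_1-tu_2\big)^{10}\in\F_p[u_1,u_2].
\]
Put $e=A(\pi_1,\pi_2)\e$, $L_0=A(\pi_1,\pi_2)T$ and $L=L_0+\Z_p\,p^{-1}e$. The class of $\e$ in $T/pT$ is $G_\Q$-invariant. So by (\ref{pi}), $L_0$ and $L$ are stable, and $L/L_0$ is zero or $\F_p(n)$.

Proposition \ref{small} shows that $\phi_\iota(L_0)\subset\lambda^3\OO$ for every $\iota$. (When $d_\iota=0$, we apply it with $d=0$ and any $t\in S$.) Since $n$ is odd, Proposition \ref{key} applies to $\xi^+$ with $b=3$, and it gives $v(\phi_\iota(e))\geq p>n$. By (\ref{pi}) and Proposition \ref{period}, this means that
\[
d_\iota M_H(Q_\iota)=0\qquad\text{for }H=k\,A(i,j).
\]
The form $H$ has even degree $n+1\leq p-1$, and $H(1,-1,0)=H(0,1,-1)=0\neq H(-1,0,1)$. So Lemma \ref{M} (2) and (\ref{theta}) give
\[
\sum_{i=1}^{p-1}i^nt_\iota^{\,i}=\pounds_{p-1-n}(t_\iota)=0
\]
whenever $d_\iota\neq0$. Lemma \ref{many} with $h=10|S|$ now yields $30|S|\geq p-3$.
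\end{proof}

\subsection{The case $p=5$}

For $p=5$, Proposition \ref{rel} (3) is not available. We use instead the cyclic permutation $\rho$ of the coordinates, and the $\rho$-invariant forms
\[
\eta_1=\omega_{311}+\omega_{131}+\omega_{113},\qquad\eta_2=\omega_{122}+\omega_{212}+\omega_{221}.
\]

\begin{lemma}\label{ratio}
Let $P,P'\in C(W)$ have the same reduction, with $P'\notin\{P,\rho P,\rho^2P\}$. Then $\int_P^{P'}\eta_2\neq0$, and $\int_P^{P'}\eta_1\big/\int_P^{P'}\eta_2$ is congruent to $-2$ or $-1$ modulo $5W$.
\end{lemma}

\begin{proof}
If a coordinate of the reduction vanishes, Lemma \ref{tangent} (2) gives the ratio $-2$. Otherwise the reduction is a zero of $\Pi=x^2+xy+y^2$. So it is the reduction of a fixed point $P_0=(1:\theta:\theta^2)\in C(W)$ of $\rho$, where $\theta$ is a primitive cube root of unity.

Put $E=(X+Y+Z)/(X+\theta^2Y+\theta Z)$. It vanishes at $P_0$, and $dE/dx$ is a unit there. So $E/\lambda$ is a coordinate on $D(P_0)$, and $\rho$ multiplies it by a primitive cube root of unity. Hence
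\[
\eta_n=\sum_{m\geq0}b_{n,m}E^{3m+2}\,dE,\qquad v(b_{n,m})\geq-(3m+2).
\]
In terms of the elementary symmetric functions $\Sigma_1,\Sigma_2,\Sigma_3$ of $X,Y,Z$, the equation of $C$ is
\[
5\Sigma_2(\Sigma_3+\Sigma_1^3-\Sigma_1\Sigma_2)=\Sigma_1^2(5\Sigma_3+\Sigma_1^3).
\]
Thus $\Sigma_2/\Sigma_1^2$ takes the value $1$ at $P_0$. The forms $\eta_1$ and $\eta_2$ are the products of $(Z\,dX-X\,dZ)/Y^4$ with $\Sigma_1^2-2\Sigma_2$ and $\Sigma_2$, respectively. So $b_{2,0}$ is a unit and $b_{1,0}=-b_{2,0}$.

The numbers $a=E(P)^3$ and $a'=E(P')^3$ are distinct elements of $5^3W$. We have
\[
\frac3{a'-a}\int_P^{P'}\eta_n=\sum_{m\geq0}\frac{b_{n,m}}{m+1}\cdot\frac{a'^{\,m+1}-a^{m+1}}{a'-a}.
\]
The term with $m\geq1$ has valuation at least $12m-(3m+2)-v(m+1)>0$. So the ratio is congruent to $-1$.
\end{proof}

\begin{thm}\label{five}
Suppose that $p=5$. Then the open subgroup $\Gamma^6$ fixes every point of $C(F_\infty)$, and $C(F_\infty)$ is finite.
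\end{thm}

\begin{proof}
By Faltings' theorem, it suffices to show that $\gamma P\in\{P,\rho P,\rho^2P\}$ for all $P\in C(F_\infty)$ and $\gamma\in\Gamma$. Suppose not. By Lemma \ref{tangent} (1) and Lemma \ref{ratio}, for a suitable $m$ the new element
\[
\xi=5^{-m}(1+\rho+\rho^2)(\gamma P-P)
\]
is integral, and the entries of $\lv_\iota(\xi)$ at $(1,1,3)$ and $(2,2,1)$ are $r_\iota d_\iota$ and $d_\iota$. Here $r_\iota\in\{-1,-2\}$, and some $d_\iota$ is nonzero. Fix such an $\iota$, and write $d,r$ and $d',r'$ for the values at $\iota$ and $\iota c$.

Let $H_0$ be the characteristic function of the set of multiples of $(1,1,3)$, and $H_1=iH_0$. Then $\langle H_0,\lv_\iota(\xi)\rangle=d(r-1)$ and $\langle H_1,\lv_\iota(\xi)\rangle=d(r-2)$. Proposition \ref{rel} (1) and (2), applied to $\xi\mp c\xi$, give
\[
d(r-2)=d'(r'-2),\qquad d(r-1)=-d'(r'-1).
\]
Hence $\frac{r-1}{r-2}=-\frac{r'-1}{r'-2}$. Both fractions lie in $\{-1,2\}\subset\F_5$, so this is impossible.
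\end{proof}

Proposition \ref{stepanov} and Theorems \ref{seven} and \ref{five} together prove Main Theorem \ref{main}.

\end{document}
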